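\documentclass[11pt,a4paper]{article}
\usepackage[mathscr]{eucal}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\scB{{\mathscr B}}
\newcommand\scM{{\mathscr M}}
\newcommand\scN{{\mathscr N}}
\newcommand\scO{{\mathscr O}}
\newcommand\scQ{{\mathscr Q}}
\newcommand\scW{{\mathscr W}}
\newcommand\eps{\varepsilon}
\newcommand\rmi{\mathrm{i}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Res}{Res}

\title{A short proof of the non-integrability\\ of the planar $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an elementary proof of the theorem of Maciejewski, Przybylska and
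Combot on the non-integrability of the planar $n$-body problem with fixed
energy and angular momentum. We show that for $n\geq3$ every rational first
integral on such a level is constant, even when both fixed values are zero.
The proof rests on two residues computed along straight-line motions.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $n\geq3$ points with positive masses $m_1,\ldots,m_n$ move in a plane under
their mutual Newtonian attraction, the gravitational constant being one. We
denote their positions by $r_i$, their velocities by $v_i$, and their mutual
distances by $d_{ij}$. With the momenta $p_i=m_iv_i$, the motion is governed by
the Hamiltonian
\begin{equation}
H=T+V,\qquad T=\frac12\sum_{i=1}^n m_i\,v_i\cdot v_i,\qquad
V=-\sum_{i<j}\frac{m_im_j}{d_{ij}}.
\end{equation}
In the barycentric frame there are $N=2n-2$ degrees of freedom, and $H$
commutes with the angular momentum
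\begin{equation}
C=\sum_{i=1}^n m_i\,r_i\wedge v_i,\qquad\text{where}\quad x\wedge y=\det[x,y].
\end{equation}

The first general result on further first integrals is due to
H.~Bruns~\cite{Bruns}, who proved that the algebraic ones are functions of the
classical integrals. His argument was corrected by
H.~Poincar\'e~\cite{Poincare}; later accounts are \cite[Ch.~XIV]{Whittaker} and
\cite{JT}. Meromorphic non-integrability of the planar problem was established
for three bodies by A.~Tsygvintsev~\cite{Ts01}, see also \cite{BW,Ts07}, and for
any number of bodies by T.~Combot~\cite{Combot15}.

A system without additional global integrals may still have some on a single
level of $H$ and $C$. Potentials which are integrable only for special values
of these functions are given in~\cite{Combot12}. For the $n$-body problem,
integrability on a level $(H,C)=(h,c)\neq(0,0)$ was excluded for equal masses
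in~\cite{Combot12}, and for all positive masses by A.\,J.~Maciejewski,
M.~Przybylska and T.~Combot \cite[Theorem~1.1]{MPC}. They study the differential
Galois group of the variational equations along collinear homographic
solutions. Their proof uses theorems of Casale, Moulton and Conley, a splitting
which goes back to Tschauner, and the Kovacic algorithm applied in several
cases. The levels with $c=0$ are taken from earlier work of Combot.

We work in the setting of~\cite{MPC}. All variables are complex, the product
$x\cdot y$ on $\CC^2$ is bilinear, and the distances are additional
coordinates, as in~\cite{Combot13}. Put
\[
E=\Big\{x=(x_1,\ldots,x_n)\in(\CC^2)^n \;\Big|\; \sum_i m_ix_i=0\Big\},
\qquad x_{ij}=x_i-x_j,
\]
so that $\dim E=N$. The phase space and the level are
\begin{align}
\scM&=\big\{(r,v,d)\in E\times E\times(\CC^*)^{n(n-1)/2}\;\big|\;
d_{ij}^2=r_{ij}\cdot r_{ij}\ \text{ for } i<j\big\},\\
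\scM_{h,c}&=\big\{(r,v,d)\in\scM\;\big|\; H=h,\ C=c\big\}.
\end{align}
Our result is the following.

\begin{theorem}
\label{thm:main}
Let $n\geq3$, let $m_1,\ldots,m_n$ be positive, and let $h,c\in\CC$. Then every
rational first integral of the planar $n$-body problem restricted to
$\scM_{h,c}$ is constant. In particular, the problem is not integrable on
$\scM_{h,c}$.
\end{theorem}

This contains Theorem~1.1 of~\cite{MPC}. In addition, it rules out even one
additional integral, and it covers the level $(0,0)$, which is left out there.
Like that theorem, it concerns rational integrals. Our method gives no
information on the Galois groups computed in~\cite{MPC}.

When the distances are of order $1/\eps$, the problem is a perturbation of free
motion of size $\eps$. We expand a first integral in $\eps$ and proceed in three
steps, which are the same for all $n$, $h$ and $c$.
\begin{enumerate}
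\item At the first order, a residue at $t=\infty$ has to vanish. This forces
the leading term to depend on the velocities only.
\item At the second order, another residue has to vanish. This forces the
leading term to be constant.
\item By homogeneity, the integral itself is constant.
\end{enumerate}
In the first two steps the signs of the distances can be changed independently,
so a single residue yields a condition for each pair of bodies.

The plan of starting from an integral of free motion, and constraining it by
the absence of logarithms in the following terms, is that of Bruns. Our
contribution is to carry it out on a single level and to reduce it to two
residues and one lemma of linear algebra. The residues reflect the logarithmic
term in Chazy's asymptotics of hyperbolic motions~\cite{Chazy}. That term, and
perturbations of the free flow at infinity, are studied for real solutions
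in~\cite{DMMY}. We use no result of these works, nor of~\cite{MPC}. Only basic
facts about algebraic varieties are assumed.

\section{Integrability on a level of the classical integrals}
\label{sec:level}

Let $J$ be the rotation of $\CC^2$ by a right angle, so that
$x\wedge y=Jx\cdot y$. We let it act on $E$ body by body. The bilinear form
$\ip{x}{y}=\sum_i m_i\,x_i\cdot y_i$ is positive definite on the real vectors of
$E$, hence non-degenerate on $E$. Orthogonal complements and gradients in $E$
refer to this form. We have $T=\frac12\ip{v}{v}$ and
$C=\ip{Jr}{v}=-\ip{r}{Jv}$.

The letter $e$ denotes a pair $\{i,j\}$ of distinct indices, and $x_e=x_{ij}$
with $i<j$. Define a linear map $P_e=P_{ij}=P_{ji}$ of $E$ by
\[
(P_ex)_i=m_jx_{ij},\qquad (P_ex)_j=m_ix_{ji},\qquad
(P_ex)_k=0\quad\text{for }k\notin e.
\]
It satisfies
\begin{equation}
\label{eq:P}
\ip{P_ex}{y}=m_im_j\,x_e\cdot y_e .
\end{equation}
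The equations of motion on $\scM$ are
\begin{equation}
\label{eq:motion}
\dot r=v,\qquad \dot d_e=\frac{r_e\cdot v_e}{d_e},\qquad
\dot v=a:=-\sum_e\frac{P_er}{d_e^3}.
\end{equation}
We write this vector field as $D_0+D_1$. Here $D_0$ is the field of free motion,
obtained by replacing $a$ with zero, and $D_1G=\ip{\nabla_vG}{a}$.

The squared distances factor as $r_e\cdot r_e=\zeta_e^+(r)\,\zeta_e^-(r)$, where
\[
\zeta_e^\pm(r)=(1,\pm\rmi)\cdot r_e .
\]
Any two of these $n(n-1)$ linear forms are linearly independent on $E$. Below,
\emph{generic} means belonging to a suitable dense Zariski open set.

The next fact is also proved in~\cite{MPC}. We give a short argument for it.

\begin{proposition}
\label{pro:irr}
The variety $\scM_{h,c}$ is irreducible.
\end{proposition}

\begin{proof}
The manifold $\scB=\{(r,d)\mid r\in E,\ d_e^2=r_e\cdot r_e\neq0\}$ is a covering
of the complement of the hyperplanes $\zeta_e^\pm=0$ in $E$. A small loop around
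$\zeta_e^+=0$ changes the sign of $d_e$ only. Hence $\scB$ is connected, and so
irreducible, of dimension $N$.

The fibre of $\scM_{h,c}$ over $(r,d)\in\scB$ is given by $T=h-V$ in an affine
hyperplane parallel to $(Jr)^\perp$. The rank of $T$ on $(Jr)^\perp$ is at least
$N-2>0$, so every fibre is a quadric of dimension $N-2$. If $\ip{r}{r}\neq0$,
the rank is $N-1\geq3$ and the fibre is irreducible. Each component of
$\scM_{h,c}$ has dimension at least $2N-2$. It therefore dominates $\scB$ and
contains the whole fibre over a generic point. Thus there is only one component.
\end{proof}

A \emph{rational first integral} on $\scM_{h,c}$ is a rational function $F$ on
this variety with $(D_0+D_1)F=0$. For our system, Definition~2.1 of~\cite{MPC}
reads as follows.

\begin{definition}
The problem is \emph{integrable on} $\scM_{h,c}$ if there are rational functions
$I_3,\ldots,I_N$ on $\scM$ such that all Poisson brackets of
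$H,C,I_3,\ldots,I_N$ vanish on $\scM_{h,c}$, and the differentials of these $N$
functions are linearly independent on a dense open subset of $\scM_{h,c}$.
\end{definition}

In this situation the restriction of $I_3$ to $\scM_{h,c}$ is a rational first
integral. It is not constant, because at a generic point $\mathrm{d}I_3$ does
not vanish on the tangent space $\ker\mathrm{d}H\cap\ker\mathrm{d}C$. So the
second assertion of Theorem~\ref{thm:main} follows from the first.

\section{Free motion and its first integrals}
\label{sec:free}

Let $\scQ$ be the set of $v\in E$ such that $T(v)=h$ and
\begin{equation}
\label{eq:generic}
v_i\cdot v_i\neq0,\qquad v_{ij}\cdot v_{ij}\neq0,\qquad
v_{ij}\wedge v_{ik}\neq0\qquad\text{for all distinct } i,j,k.
\end{equation}
The polynomial $T-h$ is irreducible, since $T$ has rank $N\geq4$. Each quadratic
form in~\eqref{eq:generic} is non-zero on $E$ but vanishes at some non-zero real
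vector, so it is not a multiple of $T-h$. Hence $\scQ$ is non-empty and
irreducible, also for $h=0$. It is smooth, with tangent spaces
$T_v\scQ=v^\perp$.

We shall use free motions with zero angular momentum, whatever the value of $c$.
Put
\begin{gather*}
L_v=(Jv)^\perp=\{r\in E\mid C(r,v)=0\},\qquad
\scN=\{(r,v)\mid v\in\scQ,\ r\in L_v\},\\
\scW_0=\{(r,v,d)\in\scM\mid (r,v)\in\scN\}.
\end{gather*}
The variety $\scN$ is a vector bundle over $\scQ$, so it is smooth and
irreducible. The field $D_0$ is tangent to $\scW_0$.

The following lemma is the familiar infinitesimal rigidity of a complete
framework in the plane, applied to the points $v_1,\ldots,v_n$.

\begin{lemma}
\label{lem:span}
For $v\in\scQ$, the vectors $P_ev$ span $L_v$, and the vectors $JP_ev$ span
$T_v\scQ$.
\end{lemma}

\begin{proof}
By~\eqref{eq:P}, a vector $y\in E$ is orthogonal to all $P_ev$ if and only if
$y_e\cdot v_e=0$ for all $e$. The vector $Jv$ has this property. If $y$ has it,
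then $y_{12}$ is a multiple of $Jv_{12}$, and after subtracting a multiple of
$Jv$ we may assume that $y_1=y_2$. For $k\geq3$ the vector $y_{k1}=y_{k2}$ is
then orthogonal to $v_{k1}$ and $v_{k2}$, which form a basis of $\CC^2$. So all
$y_i$ are equal, and $y=0$. Thus the span of the $P_ev$ is $(Jv)^\perp$. The
isometry $J$ maps this space onto $v^\perp$.
\end{proof}

For $(r,v)\in\scN$, let $\Gamma_{r,v}$ be the set of all points of $\scW_0$ lying
over the line $\{(r+tv,v)\mid t\in\CC\}$. On it $D_0=\mathrm{d}/\mathrm{d}t$.

\begin{proposition}
\label{pro:sheets}
For generic $(r,v)\in\scN$, the set $\Gamma_{r,v}$ is a connected Riemann
surface. The variety $\scW_0$ is smooth and irreducible.
\end{proposition}

\begin{proof}
Fix $v\in\scQ$. We claim that any two of the forms $\zeta_e^\pm$, say $\zeta$ and
$\zeta'$, remain linearly independent on $L_v$. Otherwise
$C(r,v)=\alpha\zeta(r)+\beta\zeta'(r)$ for some $\alpha,\beta\in\CC$ and all
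$r\in E$. Both sides are invariant under translations, so the identity holds on
$(\CC^2)^n$. Take an index $k$ outside the pair which defines $\zeta$, and
compare the coefficients of $r_k$. We find that $Jv_k$ is a multiple of
$(1,\pm\rmi)$. Then $v_k\cdot v_k=0$, contrary to~\eqref{eq:generic}.

Over the line we have
\[
d_e^2=\big(\zeta_e^+(r)+t\zeta_e^+(v)\big)\big(\zeta_e^-(r)+t\zeta_e^-(v)\big),
\qquad \zeta_e^\pm(v)\neq0.
\]
By the claim, the $n(n-1)$ roots $-\zeta_e^\pm(r)/\zeta_e^\pm(v)$ are distinct
for generic $(r,v)\in\scN$. A loop in the $t$-plane around one root changes the
sign of the corresponding $d_e$ and of no other distance. Hence $\Gamma_{r,v}$
is connected.

Finally, $\scW_0$ is an unramified covering of a dense Zariski open subset of
$\scN$, and its generic fibre lies in a connected curve $\Gamma_{r,v}$. So
$\scW_0$ is smooth and connected.
\end{proof}

By a \emph{free integral} we mean a rational function $g(r,v)$ on $E\times E$
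which is defined at generic points of $\scN$ and satisfies
\begin{equation}
\label{eq:free}
g(r+tv,v)=g(r,v)
\end{equation}
identically. Such a function does not involve the distances, and $D_0g=0$ on the
whole of $\scM$.

\begin{proposition}
\label{pro:ext}
Every rational function $G$ on $\scW_0$ with $D_0G=0$ is the restriction of a
free integral.
\end{proposition}

\begin{proof}
By Proposition~\ref{pro:sheets}, $G$ is constant on a generic curve
$\Gamma_{r,v}$. So it is invariant under all changes of signs of the $d_e$, and
it descends to a rational function on $\scN$ which is constant along the lines
$(r+tv,v)$. Represent it by a quotient $\tilde g$ of polynomials on $E\times E$,
with denominator non-zero at some $(r^0,v^0)\in\scN$. Choose a linear form
$\lambda$ on $E$ with $\lambda(v^0)\neq0$, and put
\[
g(r,v)=\tilde g\Big(r-\frac{\lambda(r-r^0)}{\lambda(v)}\,v,\;v\Big).
\]
This function is defined at $(r^0,v^0)$, satisfies~\eqref{eq:free}, and agrees
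with $\tilde g$ on $\scN$.
\end{proof}

\section{Equations at large distances}
\label{sec:large}

Replace $(r,v,d)$ with $(r/\eps,v,d/\eps)$, where $\eps\neq0$. The vector
field~\eqref{eq:motion} becomes $\eps D$, where
\[
D=D_0+\eps D_1,
\]
and the equations of the level become
\begin{equation}
\label{eq:W}
T+\eps V=h,\qquad C=\eps c.
\end{equation}
We now regard $\eps$ as a variable with $D\eps=0$, and allow it to vanish. Let
$\scW\subset\scM\times\CC$ be defined by equations~\eqref{eq:W} and
inequalities~\eqref{eq:generic}. Its section $\eps=0$ is $\scW_0$. The field $D$
annihilates $T+\eps V$ and $C$, so it is tangent to $\scW$. On $\scW_0$ it
coincides with $D_0$.

\begin{proposition}
\label{pro:order}
The variety $\scW$ is irreducible. Let $\scO$ be the ring of rational functions
on $\scW$ which are defined at generic points of $\scW_0$. An element of $\scO$
vanishing on $\scW_0$ is divisible by $\eps$ in $\scO$. Every non-zero rational
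function on $\scW$ equals $\eps^k\Psi$, with $k\in\mathbb{Z}$, $\Psi\in\scO$ and
$\Psi|_{\scW_0}\neq0$.
\end{proposition}

\begin{proof}
On $\scW_0$ we have $\nabla_rT=0$, $\nabla_vT=v\neq0$ and $\nabla_rC=-Jv\neq0$.
By the implicit function theorem, $\scW$ is smooth near $\scW_0$, and $\eps$ is
one of its local coordinates there. In particular, $\scW\setminus\scW_0$ is dense
in $\scW$. The scaling identifies $\scW\setminus\scW_0$ with a Zariski open subset
of $\scM_{h,c}\times\CC^*$, so $\scW$ is irreducible by
Proposition~\ref{pro:irr}. The other assertions hold because $\eps$ vanishes to
the first order along the smooth irreducible hypersurface $\scW_0$. The integer
$k$ is the order of the function along this hypersurface.
\end{proof}

Next we describe the obstruction. Take a generic $(r,v)\in\scN$ and any system
$s=(s_e)$ of square roots of the numbers $v_e\cdot v_e$. It determines a branch
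of $\Gamma_{r,v}$ near $t=\infty$, on which the distances are Laurent series
\[
d_e(t)=s_et+O(1)
\]
in $1/t$. A rational function $G$ on $\scW_0$ becomes a Laurent series on this
branch, and we denote its coefficient of $1/t$ by $\Res_sG$. The derivative of a
Laurent series has no such term. Therefore
\begin{equation}
\label{eq:exact}
\Res_s D_0G=0\qquad\text{for every choice of the signs of the } s_e.
\end{equation}

We shall also need the free integrals $\ell_e=r_e\wedge v_e$. For distinct
$i,j,k$ and $v\in\scQ$, the definition of $P_{ij}$ gives
\begin{equation}
\label{eq:ell}
\ell_{ij}=0,\qquad \ell_{ik}=m_j\,v_{ij}\wedge v_{ik}\neq0
\qquad\text{at}\quad r=P_{ij}v\in L_v .
\end{equation}
In particular, no $\ell_e$ vanishes identically on $\scN$. The two residues used
in the proof are given by the following lemma. It is a direct calculation, which
is carried out in Appendix~\ref{app:res}.

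\begin{lemma}
\label{lem:res}
If $g$ is a free integral, then
\begin{equation}
\label{eq:res1}
\Res_sD_1g=\sum_e\frac{\ip{\nabla_rg}{P_ev}}{s_e^3}.
\end{equation}
Let $f(v)$ be a rational function on $E$ defined at generic points of $\scQ$,
and put
\begin{equation}
\label{eq:u}
u=\sum_e\frac{\ip{\nabla f}{JP_er}}{\ell_e\,d_e},\qquad
\varphi_e(v)=\ip{\nabla f}{JP_ev}.
\end{equation}
Then $D_0u=D_1f$ on $\scM$, and
\begin{equation}
\label{eq:res2}
\Res_sD_1u=\sum_{e,e'}
\frac{\varphi_e\;v_e\wedge(P_{e'}v)_e}{\ell_e^2\,s_e\,s_{e'}^3}.
\end{equation}
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Let $F\neq0$ be a rational first integral on $\scM_{h,c}$. By
Proposition~\ref{pro:order}, on $\scW$ we can write
\begin{equation}
\label{eq:lead}
\widetilde F:=F(r/\eps,v,d/\eps)=\eps^\kappa\Psi,\qquad
\kappa\in\mathbb{Z},\quad\Psi\in\scO,\quad\Psi|_{\scW_0}\neq0,
\end{equation}
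and $D\Psi=0$. We first show that $\Psi$ is constant on $\scW_0$.

\subsection{The first order}

The restriction $\Psi|_{\scW_0}$ is annihilated by $D_0$. By
Propositions~\ref{pro:ext} and~\ref{pro:order}, we have $\Psi=g_0+\eps\Phi$,
where $g_0$ is a free integral and $\Phi\in\scO$. Then
$0=D\Psi=\eps(D_1g_0+D\Phi)$, and so
\[
D_1g_0=-D_0\Phi\qquad\text{on }\scW_0 .
\]
By~\eqref{eq:exact} and~\eqref{eq:res1}, at a generic point of $\scN$
\[
\sum_e\frac{\ip{\nabla_rg_0}{P_ev}}{s_e^3}=0
\]
for all choices of signs. Changing the sign of one $s_e$ and subtracting, we get
$\ip{\nabla_rg_0}{P_ev}=0$ for each $e$. By Lemma~\ref{lem:span}, $g_0$ is
constant along the fibres $L_v$ of $\scN$. Hence $\Psi|_{\scW_0}$ is a rational
function of $v\in\scQ$ alone. We represent it by a rational function $f(v)$ on
$E$, defined at generic points of $\scQ$.

\subsection{The second order}

Define $u$ and $\varphi_e$ by~\eqref{eq:u}. Since $D_0f=0$ and $D_0u=D_1f$, we
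have
\[
D(f-\eps u)=-\eps^2D_1u .
\]
Write $\Psi=f-\eps u+\eps\Psi_1$ with $\Psi_1\in\scO$. Then $D\Psi=0$ means that
\begin{equation}
\label{eq:Psi1}
D\Psi_1=\eps D_1u .
\end{equation}
In particular, $D_0\Psi_1=0$ on $\scW_0$. As before,
$\Psi_1=g_1+\eps\Psi_2$, where $g_1$ is a free integral and $\Psi_2\in\scO$. We
insert this into~\eqref{eq:Psi1}, divide by $\eps$, and obtain
\[
D_1u-D_1g_1=D_0\Psi_2\qquad\text{on }\scW_0 .
\]
By~\eqref{eq:exact} and Lemma~\ref{lem:res}, at a generic point of $\scN$
\begin{equation}
\label{eq:second}
\sum_{e,e'}\frac{\varphi_e\;v_e\wedge(P_{e'}v)_e}{\ell_e^2\,s_e\,s_{e'}^3}
=\sum_e\frac{\ip{\nabla_rg_1}{P_ev}}{s_e^3}
\end{equation}
for all choices of signs.

Fix distinct $i,j,k$, and take the part of~\eqref{eq:second} which is odd both in
$s_{ij}$ and in $s_{ik}$. Each term on the right involves only one $s_e$, so the
unknown function $g_1$ drops out. On the left two terms remain. Since
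$(P_{ik}v)_{ij}=m_kv_{ik}$ and $(P_{ij}v)_{ik}=m_jv_{ij}$, they give
\[
(v_{ij}\wedge v_{ik})
\left(\frac{m_k\varphi_{ij}}{\ell_{ij}^2\,s_{ij}\,s_{ik}^3}
-\frac{m_j\varphi_{ik}}{\ell_{ik}^2\,s_{ik}\,s_{ij}^3}\right)=0 .
\]
The first factor is non-zero, so
\begin{equation}
m_k\,(v_{ij}\cdot v_{ij})\,\varphi_{ij}(v)\,\ell_{ik}^2
=m_j\,(v_{ik}\cdot v_{ik})\,\varphi_{ik}(v)\,\ell_{ij}^2 .
\end{equation}
For a fixed generic $v\in\scQ$, both sides are polynomials in $r$, and hence the
equality holds for all $r\in L_v$. Taking $r=P_{ij}v$ and using~\eqref{eq:ell},
we find that $\varphi_{ij}(v)=0$.

As $n\geq3$, this applies to every pair $\{i,j\}$. So $\nabla f$ is orthogonal
to all the vectors $JP_ev$, which span $T_v\scQ$ by Lemma~\ref{lem:span}. Since
$\scQ$ is irreducible, $f$ is constant on it. Thus $\Psi|_{\scW_0}$ is a constant
$\gamma$, and $\gamma\neq0$ by~\eqref{eq:lead}.

\subsection{Homogeneity}

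The map $(r,v,d,\eps)\mapsto(2r,v,2d,2\eps)$ preserves $\scW$, $\scW_0$ and
$\widetilde F$. By~\eqref{eq:lead}, it multiplies $\Psi$ by $2^{-\kappa}$.
Restricting to $\scW_0$, we get $\gamma=2^{-\kappa}\gamma$, so $\kappa=0$.

We have shown that for every non-zero rational first integral $F$, the function
$\widetilde F$ belongs to $\scO$ and takes a non-zero constant value $\gamma$ on
$\scW_0$. Now $F-\gamma$ is also a rational first integral, and
$\widetilde F-\gamma$ vanishes on $\scW_0$. Therefore $F-\gamma=0$, and
Theorem~\ref{thm:main} is proved. \qed

\appendix

\section{Proof of Lemma~\ref{lem:res}}
\label{app:res}

On the branch of $\Gamma_{r,v}$ determined by $s$, the acceleration
in~\eqref{eq:motion} is
\begin{equation}
\label{eq:b}
a=\frac{b}{t^2}+O(t^{-3}),\qquad b=-\sum_{e'}\frac{P_{e'}v}{s_{e'}^3}.
\end{equation}
Differentiating~\eqref{eq:free} with respect to $r$ and $v$, we get
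\[
(\nabla_vg)(r+tv,v)=\nabla_vg(r,v)-t\,\nabla_rg(r,v).
\]
Hence $D_1g=-\ip{\nabla_rg}{b}\,t^{-1}+O(t^{-2})$ on the branch, which
proves~\eqref{eq:res1}.

For $x,y\in\CC^2$ we have $(x\cdot x)y-(x\cdot y)x=(x\wedge y)Jx$. It follows
that $D_0(r_e/d_e)=\ell_eJr_e/d_e^3$. Since $D_0\ell_e=0$ and $J^2=-1$,
\[
D_0\Big(\frac{Jr_e}{\ell_e\,d_e}\Big)=-\frac{r_e}{d_e^3}.
\]
This is the classical identity behind Hamilton's circular hodograph of the
Kepler problem. The components of $P_er$ are constant multiples of $r_e$, so it
yields $D_0u=\ip{\nabla f}{a}=D_1f$.

Finally, write $u=\sum_eu_e/\ell_e$, where $u_e=\ip{\nabla f}{JP_er}/d_e$. Since
$D_1\ell_e=r_e\wedge a_e$,
\[
D_1u=\sum_e\Big(\frac{D_1u_e}{\ell_e}-\frac{u_e\;r_e\wedge a_e}{\ell_e^2}\Big).
\]
On the branch, $v$ and $\ell_e$ are constant and $r/d_e$ is bounded as
$t\to\infty$. So $\nabla_vu_e$ is bounded, and
\[
D_1u_e=O(t^{-2}),\qquad u_e=\frac{\varphi_e}{s_e}+O(t^{-1}),\qquad
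r_e\wedge a_e=\frac{v_e\wedge b_e}{t}+O(t^{-2}).
\]
Consequently
\[
\Res_sD_1u=-\sum_e\frac{\varphi_e\;v_e\wedge b_e}{\ell_e^2\,s_e}.
\]
Substituting $b$ from~\eqref{eq:b} gives~\eqref{eq:res2}. \qed

\end{document}
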